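\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\I}{\mathbf i}
\newcommand{\dd}{\,\mathsf d}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sK}{\mathsf K}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\KPZ}{\mathrm{KPZ}}
\newcommand{\IG}{\mathrm{Gamma}^{-1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

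\title[Multi-layer Whittaker processes and the open KPZ equation]{Integral formulas for multi-layer Whittaker processes and cumulants of the open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Barraquand computed the multipoint Laplace transform of the two-layer Whittaker process along a horizontal path. We extend this formula to any even number of layers and any down-right path. Sending the number of layers to infinity, we obtain all large time cumulants of the free energy of the log-gamma polymer on a strip. For the KPZ equation on $[0,L]$, we compute $\lim_{t\to\infty} t^{-1}\log\E[e^{\sigma h(t,0)}]$ for every real $\sigma$ and all boundary parameters. This proves the formula for the cumulants predicted by Barraquand and Le Doussal.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
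The stationary measure of the log-gamma polymer on a strip is the top layer of a two-layer Gibbs measure \cite{BCY}. Barraquand \cite[Theorem 1.11]{B} wrote its multipoint Laplace transform along a horizontal path as a contour integral, and did the same for geometric last passage percolation. These formulas were reproved, continued to other boundary parameters, and used to derive phase diagrams in \cite{BSW,BW}. The stationary measure of the open KPZ equation is now known for all boundary parameters \cite{DGR,SY}; see also \cite{HW}.

These results concern increments at a fixed time. Much less is known about the growth of the height. Its mean is computed in \cite[Theorem 4.1]{B}, under an unproved convergence assumption in the case of the KPZ equation, and the order of its variance is found in \cite{CDZ}. Barraquand and Le Doussal \cite{BLD} predicted all large time cumulants by non-rigorous methods, following \cite{BD} for the periodic equation and \cite{GLMV,La,LP} for open ASEP.

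We show that the formula of \cite{B} is the first of a sequence of formulas which, taken together, also control the time direction.
\begin{enumerate}
\item We prove a multipoint integral formula for $n$ layers on any down-right path. Both extensions are raised in \cite[Remarks 1.3 and 1.14]{B}.
\item Letting $n\to\infty$, we compute the growth rate of all negative moments of the partition function, and all cumulants of the free energy.
\item We compute the growth rate of all real moments for the open KPZ equation, with arbitrary boundary parameters and no unproved assumption.
\end{enumerate}

\subsection{Definitions of the models}
We write $\Gamma(a\pm z)=\Gamma(a+z)\Gamma(a-z)$, $\psi=\Gamma'/\Gamma$, $\dd z=\frac{dz}{2\I\pi}$, and $\Sigma z=z_1+\dots+z_n$. Throughout, $N\ge2$.

\begin{definition}[Log-gamma polymer on a strip]
Let $\alpha>0$ and $u,v>-\alpha$. For $j\ge1$ and $j\le i\le j+N$, let $\omega_{i,j}$ be independent, with law $\IG(\alpha+u)$ if $i=j$, $\IG(\alpha+v)$ if $i=j+N$, and $\IG(2\alpha)$ otherwise. Given positive numbers $Z(i,0)$, $0\le i\le N$, set
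\[Z(i,j)=\omega_{i,j}\big(Z(i-1,j)+Z(i,j-1)\big),\]
with $Z=0$ outside the strip. The free energy is $H=\log Z$.
\end{definition}

\begin{definition}[Open KPZ equation]
Let $L>0$ and $u,v\in\R$. The height is $h=\log Z$, where $Z$ is the mild It\^o solution on $[0,L]$ of
\[\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\quad \partial_xZ(t,0)=(u-\tfrac12)Z(t,0),\quad \partial_xZ(t,L)=-(v-\tfrac12)Z(t,L),\]
and $\xi$ is a space-time white noise. The initial height is continuous and independent of $\xi$, and $\log\int_0^L e^{h(0,x)}dx$ has all exponential moments. It may for instance be deterministic or stationary.
\end{definition}

\begin{definition}[Multi-layer Whittaker process]
Let $n$ be even. For $\la,\mu\in\R^n$, set $f_u(\la)=e^{-u(\la_1-\la_2+\dots+\la_{n-1}-\la_n)}$ and
\[\Psi_a(\la/\mu)=\exp\Big(-a\,\Sigma(\la-\mu)-\sum_{j=1}^ne^{\mu_j-\la_j}-\sum_{j=1}^{n-1}e^{\la_{j+1}-\mu_j}\Big).\]
Encode a down-right path by $\tau\in\{+,-\}^N$, with $+$ for a horizontal step, and let $\alpha_1,\dots,\alpha_N>0$. If $F(\la^0,\dots,\la^N)$ is invariant under a common translation of all coordinates, put
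\[\langle F\rangle_{n,\tau}=\int_{\la^0_n=0}F\;f_u(\la^0)f_v(\la^N)\prod_{\tau_r=+}\Psi_{\alpha_r}(\la^r/\la^{r-1})\prod_{\tau_r=-}\Psi_{\alpha_r}(\la^{r-1}/\la^r)\,d\boldsymbol\la .\]
The $j$-th layer is $(\la^0_j,\dots,\la^N_j)$.
\end{definition}
For $n=2$ and $u+v>0$, this measure is finite and its top layer is the stationary free energy along $\tau$ \cite{BCY}. For $n\ge4$ it is infinite, and the observables below bind the top layer to the bottom one.

\subsection{Main results}
Let $\cH_s=\{z\in\C^n:\Sigma z=s,\ \Re z_1=\dots=\Re z_n\}$, with the measure $\dd z_1\cdots\dd z_{n-1}$, and let
\[\Delta(z)=\frac1{n!}\prod_{j\ne l}\frac1{\Gamma(z_j-z_l)},\qquad B_u(z)=\frac1{\Gamma(\Sigma z)}\prod_{j}\Gamma(u+z_j)\prod_{j<l}\Gamma(z_j+z_l).\]

\begin{theorem}\label{th:layers}
Let $0=x_0<\dots<x_k=N$ be integers, let $s_1>\dots>s_k>0$, and put $s_{k+1}=0$. Assume that $u+s_1/n>0$, $v+s_k/n>0$, and $\alpha_r+\tau_rs_i/n>0$ for $x_{i-1}<r\le x_i$. Then
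\begin{multline}\label{eq:layers}
\Big\langle\prod_{i=1}^ke^{-(s_i-s_{i+1})(\la_1^{x_i}-\la_n^0)}\Big\rangle_{n,\tau}
=\int_{\cH_{s_1}}\!\cdots\int_{\cH_{s_k}}B_u(z^1)B_v(z^k)\prod_{i=1}^{k-1}\frac{\prod_{j,l}\Gamma(z^i_j-z^{i+1}_l)}{\Gamma(s_i-s_{i+1})}\\
\times\prod_{i=1}^k\Big(\Delta(z^i)\prod_{r=x_{i-1}+1}^{x_i}\prod_{j=1}^n\Gamma(\alpha_r+\tau_rz^i_j)\Big),
\end{multline}
and the integral converges absolutely. For $n=2$, the condition $s_k>0$ may be dropped.
\end{theorem}
For $n=2$, replace $u$ by $u-s_1$ and write $z^i=(s_i/2+w_i,\,s_i/2-w_i)$. The left side becomes the unnormalized Laplace transform $\langle\prod_ie^{-s_i(\la_1^{x_i}-\la_1^{x_{i-1}})}\rangle_{2,\tau}$. When $\tau$ is horizontal, we recover the integral of \cite[Theorem 1.11]{B}. In general, each vertical step turns a factor $\Gamma(\alpha+s_i/2\pm w_i)$ into $\Gamma(\alpha-s_i/2\pm w_i)$.

We now turn to the time direction. Define
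\[E_\LG(\sigma)=\lim_{m\to\infty}\frac1m\log\E\big[e^{\sigma H(m,m)}\big],\qquad E_\KPZ(\sigma)=\lim_{t\to\infty}\frac1t\log\E\big[e^{\sigma h(t,0)}\big],\]
\[\Phi_\LG(w)=\frac{\Gamma(u\pm w)\Gamma(v\pm w)\Gamma(\alpha\pm w)^N}{\Gamma(\pm2w)},\qquad\Phi_\KPZ(w)=\frac{\Gamma(u\pm w)\Gamma(v\pm w)e^{Lw^2}}{\Gamma(\pm2w)}.\]
For $u,v>0$ and either weight $\Phi$, consider the equations, for a number $\zeta$ and a function $V$ on $\I\R$,
\begin{equation}\label{eq:V}
V=\log\big(1+\zeta\,\Phi\,e^{\sK V}\big),\qquad\int_{\I\R}V(w)\dd w=-2\sigma,
\end{equation}
where
\[\sK V(w)=\int_{\I\R}\big(\psi(1+w-w')+\psi(1-w+w')\big)V(w')\dd w'.\]
A solution is \emph{positive} if $\zeta>0$, $V\ge0$ is continuous, and $\int V(w)\log(2+|w|)\dd w<\infty$. There is at most one positive solution. For $\sigma$ near $0$ there is also a unique \emph{small} solution, given by a convergent power series in $\sigma$. Both facts are proved in Lemma \ref{lem:unique}.

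\begin{theorem}\label{th:LG}
\begin{enumerate}
\item[(i)] Let $u,v>0$ and $\Phi=\Phi_\LG$. For every $\sigma<0$, \eqref{eq:V} has a positive solution, and
\begin{equation}\label{eq:ELG}
E_\LG(\sigma)=\int_{\I\R}\psi(\alpha+w)V(w)\dd w .
\end{equation}
For $\sigma$ near $0$, \eqref{eq:ELG} holds with the small solution.
\item[(ii)] For all $u,v>-\alpha$, the $k$-th cumulant of $H(m,m)$ is $mE_\LG^{(k)}(0)+O(1)$. The coefficient $E_\LG^{(k)}(0)$ is real-analytic in $(u,v)$, and is therefore determined by (i).
\end{enumerate}
\end{theorem}

For the KPZ equation, we obtain a second formula that holds for all parameters. For paths $X,Y$ on $[0,L]$, set
\begin{equation}\label{eq:kab}
S(X,Y)=\int_0^Le^{Y_x-X_x}dx,\qquad k_{a,b}(X,Y)=S(X,Y)^{-a-b}e^{-b(X_L-Y_L)}.
\end{equation}
The $k_{a,b}$ are strictly positive Hilbert--Schmidt kernels on $L^2$ of the Wiener measure. Hence the operator $k_{u-\sigma,v}\,k_{-\sigma,0}$ has a positive left eigenfunction $\varrho^*$, unique up to a constant. Let $\bE_*$ be the expectation under the probability measure with density proportional to $\varrho^*(X)k_{u-\sigma,v}(X,Y)$ with respect to two independent standard Brownian motions.

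\begin{theorem}\label{th:KPZ}
Let $L>0$ and $u,v\in\R$.
\begin{enumerate}
\item[(i)] For every $\sigma\in\R$,
\begin{equation}\label{eq:Brownian}
E_\KPZ(\sigma)=-\frac\sigma{24}+\frac{u^3-(u-\sigma)^3}6+\frac{\sigma(\sigma-u-v)}2\,\bE_*\big[S^{-1}\big].
\end{equation}
This function is real-analytic in $(\sigma,u,v)\in\R^3$.
\item[(ii)] Let $u,v>0$ and $\Phi=\Phi_\KPZ$. For every $\sigma<0$, \eqref{eq:V} has a positive solution, and
\begin{equation}\label{eq:EKPZ}
E_\KPZ(\sigma)=-\frac\sigma{24}-\frac14\int_{\I\R}w^2V(w)\dd w .
\end{equation}
For $\sigma$ near $0$, \eqref{eq:EKPZ} holds with the small solution.
\item[(iii)] The $k$-th cumulant of $h(t,0)$ is $tE_\KPZ^{(k)}(0)+O(1)$. Moreover, $h(t,0)/t$ satisfies a large deviation principle with speed $t$, whose rate function is the Legendre transform of $E_\KPZ$.
\end{enumerate}
\end{theorem}
With $U=-V/2$ and $\zeta$ replaced by $-2\zeta$, equations \eqref{eq:V} and \eqref{eq:EKPZ} near $\sigma=0$ are those predicted in \cite[Section 1.3.1]{BLD}. The analyticity in $(u,v)$ expected there follows from (i). To first order in $\sigma$, \eqref{eq:EKPZ} gives $E'_\KPZ(0)=-\frac1{24}+\frac12\partial_L\log\int\Phi_\KPZ$. This is the growth rate found in \cite{B}, which thus holds unconditionally.

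\begin{remark}
The idea of iterating the operator that builds the stationary measure comes from the matrix ansatz of Lazarescu \cite{La}. Our equation \eqref{eq:wronskian} is a quantum Wronskian relation for a Baxter function, as in \cite{LP}. Free boundary processes were suggested as a route to a proof in \cite{BLD}. Here the relation comes from a double residue in \eqref{eq:layers}, and we use neither replicas nor the Bethe ansatz.
\end{remark}

\begin{remark}
We do not obtain the law of the height at finite time, and we do not treat last passage percolation. For the polymer at fixed $\alpha$, the explicit formula \eqref{eq:ELG} is proved only for $u,v>0$ and for $\sigma$ negative or small. We prove only the part of the polymer-to-KPZ convergence that we need, not the process-level statement of \cite[Conjecture 4.2]{BCY}.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:layers} proves Theorem \ref{th:layers}. Section \ref{sec:infinite} takes the limit $n\to\infty$ and proves Theorem \ref{th:LG}. Section \ref{sec:KPZ} proves Theorem \ref{th:KPZ}.

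\section{Multi-layer Whittaker process}\label{sec:layers}

\subsection{Background on Whittaker functions}
Let $\Psi_z(\la)$ be the class-one $\mathfrak{gl}_n$ Whittaker function, normalized as in \cite[Section 3.1]{B}. With $\la^*=(-\la_n,\dots,-\la_1)$ and $\mathbf 1=(1,\dots,1)$, it satisfies $|\Psi_z|\le\Psi_{\Re z}$ and
\[\Psi_z(\la^*)=\Psi_{-z}(\la),\quad\Psi_z(\la+c\mathbf1)=e^{-c\Sigma z}\Psi_z(\la),\quad\Psi_{z+c\mathbf1}(\la)=e^{-c\Sigma\la}\Psi_z(\la).\]
We say that $g$ has degree $s$ if $g(\la+c\mathbf1)=e^{sc}g(\la)$. For such $g$ and $z\in\cH_s$, put $\hat g(z)=\int_{\la_n=0}g\Psi_z$. We write $g\in L^2$ if $ge^{-s\Sigma\la/n}$ is square integrable on $\{\la_n=0\}$. Define
\[\cQ_a^+g(\la)=\int\Psi_a(\la/\mu)g(\mu)d\mu,\qquad\cQ_a^-g(\mu)=\int\Psi_a(\la/\mu)g(\la)d\la.\]

We use four known results: the Baxter eigenvalue relation \cite{GLO}, the Bump--Friedberg and Bump--Stade identities \cite[Sections 5 and 3]{OSZ}, and the Plancherel theorem (see \cite{OC,OSZ}). After integrating out translations, they read as follows, for $z\in\cH_s$:
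\begin{align}
\widehat{\cQ_a^\pm g}(z)&=\hat g(z)\prod_j\Gamma(a\pm z_j),&& a\pm s/n>0,\label{eq:baxter}\\
\widehat{f_ue^{s\la_n}}(z)&=B_u(z),&&s>0,\ u+s/n>0,\label{eq:BF}\\
\int_{\la_n=0}e^{-(s-s')\la_1}\Psi_{z'}\Psi_{-z}&=\frac{\prod_{j,l}\Gamma(z_j-z'_l)}{\Gamma(s-s')},&&z'\in\cH_{s'},\ s'<s,\label{eq:stade}\\
\int_{\la_n=0}gg'&=\int_{\cH_s}\hat g(z)\hat g'(-z)\Delta(z),&&g,g'\in L^2\text{ of degrees }s,-s.\label{eq:planch}
\end{align}
In \eqref{eq:baxter} a single sign is chosen throughout. For $n=2$, \eqref{eq:BF} is a product of two Gamma integrals and does not require $s>0$. The transform extends to a unitary map onto the symmetric functions in $L^2(\cH_s,\Delta)$.

\begin{lemma}\label{lem:L2}
Let $g$ have degree $s$. If $\int_{\la_n=0}|g|\Psi_{(s/n)\mathbf 1}<\infty$ and $\hat g\in L^2(\cH_s,\Delta)$, then $g\in L^2$ and its unitary transform is $\hat g$.
\end{lemma}
\begin{proof}
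We may assume $s=0$. Let $P_t$ be the Feynman--Kac semigroup of the Toda operator $\frac12\nabla^2-\sum_je^{\la_{j+1}-\la_j}$. It multiplies transforms by $e^{t\sum z_j^2/2}$, it preserves positivity, and $P_t\Psi_0\le\Psi_0$ (see \cite{OC}). Let $\tilde g\in L^2$ have transform $\hat g$, and let $\varphi$ be continuous with compact support on $\{\la_n=0\}$. The inversion integral for $P_t\varphi$ converges absolutely, so Fubini's theorem gives $\int gP_t\varphi=\int\tilde gP_t\varphi$. Since $|P_t\varphi|\le C\Psi_0$, we may let $t\to0$ and conclude that $g=\tilde g$.
\end{proof}

\subsection{Proof of Theorem \ref{th:layers}}
For $y,y'\in\R^n$, let $\nu,\nu'$ be the counting functions of their coordinates, and let $y_{(j)},y'_{(j)}$ be the ordered coordinates. Since $\nu-\nu'$ is integer valued,
\[\mathcal E(y,y'):=\sum_{j,l}\big(2|y_j-y'_l|-|y_j-y_l|-|y'_j-y'_l|\big)=2\int_\R(\nu-\nu')^2\ge2\sum_j|y_{(j)}-y'_{(j)}|.\]
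Put $y=\Im z$ and $y'=\Im z'$. By Stirling's formula, up to polynomial factors,
\begin{equation}\label{eq:decay}
\Delta(z)^{1/2}|B_u(z)|\lesssim e^{-\frac\pi8\mathcal E(y,-y)}\le1,\qquad
\big(\Delta(z)\Delta(z')\big)^{1/2}\prod_{j,l}|\Gamma(z_j-z'_l)|\lesssim e^{-\frac\pi4\mathcal E(y,y')}.
\end{equation}
Each edge factor $\prod_j\Gamma(\alpha_r\pm z_j)$ decays exponentially. This proves absolute convergence.

Call $g$ \emph{good} if it satisfies the first hypothesis of Lemma \ref{lem:L2} and $\Delta^{1/2}\hat g$ decays exponentially. Good functions are in $L^2$. By \eqref{eq:baxter}, \eqref{eq:BF} and \eqref{eq:decay}, the function $\cQ^{\tau_1}_{\alpha_1}(f_ue^{s_1\la_n})$ is good, and the further edge operators preserve goodness. Here and below, the integrability hypothesis is checked by evaluating the same identities at a real $z$.

Let $g$ be good of degree $s$, and let $s'<s$. By \eqref{eq:stade}, the function $e^{-(s-s')\la_1}\Psi_{z'}$ is good for each $z'\in\cH_{s'}$. Hence \eqref{eq:planch} gives
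\[\widehat{ge^{-(s-s')\la_1}}(z')=\int_{\cH_s}\hat g(z)\frac{\prod_{j,l}\Gamma(z_j-z'_l)}{\Gamma(s-s')}\Delta(z),\]
and $ge^{-(s-s')\la_1}$ is good by \eqref{eq:decay}. In this way we integrate out $\la^0,\dots,\la^{N-2}$ and obtain a good function of $\la^{N-1}$ of degree $s_k$.

The factor $f_ve^{-s_k\la_1}$ at the right boundary is the image of $f_ve^{s_k\la_n}$ under $\la\mapsto\la^*$. Its transform at $-z$ is therefore $B_v(z)$. Integrating it against the last edge gives a good function of $\la^{N-1}$ of degree $-s_k$. Pairing the two functions by \eqref{eq:planch} proves \eqref{eq:layers}.\qed

\subsection{Local moves}
The following lemma extends the local dynamics of \cite{BCY} to $n$ layers.
\begin{lemma}\label{lem:moves}
\begin{enumerate}
\item[(i)] For $a+u>0$, the product measures $f_u(\mu)\Psi_a(\la/\mu)d\mu$ and $f_u(\kappa)\Psi_a(\kappa/\la)d\kappa$ have the same mass. After normalization, $e^{\la_n-\mu_n}$ and $e^{\kappa_1-\la_1}$ have law $\IG(a+u)$, and $\kappa_{j+1}$ has the law of $\la_j+\la_{j+1}-\mu_j$ for $j<n$.
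\item[(ii)] The product measures $\Psi_\alpha(\mu/\kappa)\Psi_\alpha(\nu/\kappa)d\kappa$ and $\Psi_\alpha(\la/\mu)\Psi_\alpha(\la/\nu)d\la$ have the same mass. Under the second, $e^{\la_1}/(e^{\mu_1}+e^{\nu_1})$ has law $\IG(2\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The substitution $\kappa_{j+1}=\la_j+\la_{j+1}-\mu_j$ turns the integrand in $\kappa_{j+1}$ into the integrand in $\mu_j$ times $e^{-(a+(-1)^ju)(\la_j+\la_{j+1})}$. These factors multiply to $e^{-2a\Sigma\la+(a+u)(\la_1+\la_n)}$. The remaining factors are $\Gamma(a+u)e^{a\Sigma\la-(a+u)\la_1}$ for $\kappa$ and $\Gamma(a+u)e^{-a\Sigma\la+(a+u)\la_n}$ for $\mu$, so the masses agree.

(ii) Let $b_j=e^{\mu_j}+e^{\nu_j}$ and $c_j=e^{-\mu_j}+e^{-\nu_j}$, and substitute $\la_{j+1}=\log(b_{j+1}/c_j)-\kappa_j$ for $j<n$. The variables $\la_1$ and $\kappa_n$ give Gamma integrals. The ratio of the masses is $e^{2\alpha\Sigma(\mu+\nu)}\prod_j(c_j/b_j)^{2\alpha}=1$.
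\end{proof}

\section{Infinitely many layers}\label{sec:infinite}

\subsection{Products of random kernels}
We begin with general facts, in the spirit of the theory of positive random matrices \cite{He}. Let $I$ be a finite set or a compact interval, with a finite measure of full support. Write $\|\varphi\|=\int\varphi$ and $\|A\|=\iint A$. Let $A_1,A_2,\dots$ be i.i.d.\ continuous positive kernels on $I$, and let $a$ be an independent continuous positive function. For $\varphi>0$, put $Y_k(\varphi)=\int a\cdot A_k\cdots A_1\varphi$. Call $\sigma$ \emph{admissible} if the maxima and minima of $A_1$ and $a$ have finite moments of order $\sigma$.

\begin{lemma}\label{lem:products}
\begin{enumerate}
\item[(i)] Suppose that $c\le\E[(\int A_1d\pi)^\sigma]\le1/c$ for all probability measures $\pi$ on $I^2$. Then there is a number $\gamma(\sigma)$ such that, for all $k\ge1$,
\[\big|\log\E\|A_k\cdots A_1\|^\sigma-(k+1)\gamma(\sigma)\big|\le\log(1/c).\]
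\item[(ii)] If $\sigma$ is admissible, then $\E[Y_k(\varphi)^\sigma]\asymp\|\varphi\|^\sigma e^{k\gamma(\sigma)}$, uniformly in $k\ge2$ and $\varphi$.
\item[(iii)] If all small $\sigma$ are admissible, then $\gamma$ is analytic in a complex disc around $0$. On this disc, $\E[Y_k(\varphi)^\sigma]=\|\varphi\|^\sigma e^{k\gamma(\sigma)}(1+O(|\sigma|))$, uniformly in $k$ and $\varphi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|A_{k+l+1}\cdots A_1\|=\|A_{k+l+1}\cdots A_{l+2}\|\,\|A_l\cdots A_1\|\int A_{l+1}d\pi$, for a random probability measure $\pi$ independent of $A_{l+1}$. So $j\mapsto\log\E\|A_{j-1}\cdots A_1\|^\sigma$ is additive up to $\log(1/c)$, which gives (i). Part (ii) follows by bounding $A_1$ and $a$ by their extrema.

For (iii), equip $\{\varphi>0:\|\varphi\|=1\}$ with Hilbert's projective metric. On bounded Lipschitz functions, define
\[\mathcal P_\sigma F(\varphi)=\E\big[\|A_1\varphi\|^\sigma F(A_1\varphi/\|A_1\varphi\|)\big].\]
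The map $\varphi\mapsto\log\|A_1\varphi\|$ is $1$-Lipschitz, and its supremum norm has small exponential moments. Thus $\mathcal P_\sigma$ is analytic in operator norm near $0$.

The image of $A_1$ has diameter at most $D=2\log(\max A_1/\min A_1)$, and $A_1$ contracts the metric by the factor $\tanh(D/4)$ \cite{Bi}. Hence the oscillation and the Lipschitz constant of $\mathcal P_0^kF$ decay like $(\E\tanh(D/4))^k$, and $\mathcal P_0$ has a spectral gap. By analytic perturbation theory, $\mathcal P_\sigma$ has a simple dominant eigenvalue $e^{\gamma(\sigma)}$ for small $\sigma$. Apply $\mathcal P_\sigma^k$ to $F(\varphi)=\E[(\int a\varphi)^\sigma]$ and divide by $e^{k\gamma(\sigma)}$. The result is analytic in $\sigma$, uniformly bounded, and equal to $1$ at $\sigma=0$. This proves (iii).
\end{proof}

For the polymer, let $A_1$ be the matrix on $\{1,\dots,N\}$ that propagates $Z$ through $N$ rows, and let $a$ account for the last rows, whose number lies between $N$ and $2N$. The entries are finite sums of products of independent weights, so every $\sigma<\alpha+\min(\alpha,u,v)$ is admissible. For these $\sigma$, the limit $E_\LG(\sigma)=\gamma(\sigma)/N$ exists.

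Part (iii) and Cauchy's estimates give the cumulant asymptotics in Theorem \ref{th:LG}(ii). A small change of $(u,v)$ amounts to inserting in $\mathcal P_\sigma$ the likelihood ratio of the boundary weights, which is analytic in $(u,v)$. This proves the analyticity claimed there.

\subsection{A quadratic identity for $n$ layers}
In the rest of this section, $u,v>0$, $\sigma=-s<0$, $\alpha_r=\alpha$, and $n$ is large. For the horizontal path, write
\[\cZ_n[F]=\big\langle e^{-s(\la_1^N-\la_n^0)}F\big\rangle_{n,(+,\dots,+)}.\]
Let $G(z)=\Gamma(u+z)\Gamma(v+z)\Gamma(\alpha+z)^N$. For $m$ variables and $\Re s'>0$, define
\[J_m^{s'}[\phi]=\int_{\cH_{s'}}\phi(z)\Delta(z)\prod_{j<l}\Gamma(z_j+z_l)^2\prod_jG(z_j),\qquad R(x)=R_z(x)=\prod_j\frac{\Gamma(x-z_j)}{\Gamma(x+z_j)}.\]
By \eqref{eq:decay}, the integral converges when $\phi$ has polynomial growth. Theorem \ref{th:layers} gives $\Gamma(s)^2\cZ_n[1]=J_n^s[1]$.

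The next lemma shows that $R(x)$ represents an observable of only two layers. Set
\[r_{u,x}(t)=\frac{\Gamma(x+u)\Gamma(x-u-t)}{\Gamma(x-u)\Gamma(x+u+t)},\qquad o_{u,x}(D)=\frac1{\Gamma(s)}\int_{s/2+\I\R}\Gamma(t)\Gamma(s-t)r_{u,x}(t)e^{(s-t)D}\dd t,\]
and let $D=\la^0_{n-1}-\la^0_n$ and $D'=\la^N_1-\la^N_2$.

\begin{lemma}\label{lem:obs}
For real $x>u+s+1$ and $y>v+s+1$,
\[\Gamma(s)^2\cZ_n\big[o_{u,x}(D)\,o_{v,y}(D')\big]=J_n^s[R(x)R(y)].\]
The identity also holds with either insertion omitted on both sides.
\end{lemma}
\begin{proof}
The function $o_{u,x}$ is bounded. This is clear for $D\le0$, and for $D>0$ one moves the contour past $t=s$. Let $g_0(\mu)=f_u(\mu)e^{s\mu_n}$ and $g(\mu)=g_0(\mu)o_{u,x}(\mu_{n-1}-\mu_n)$. We claim that
\begin{equation}\label{eq:QQ}
\cQ_x^+g=\cQ_x^-g_0 .
\end{equation}
Fix $\la$, and put $a=e^{\la_{n-1}}$, $b=e^{\la_n}$, $\nu=x-u$. Under the first measure in Lemma \ref{lem:moves}(i), with parameter $x$, the variable $m=e^{\mu_{n-1}}$ has density proportional to $m^{\nu-1}e^{-m/a-b/m}$. By that lemma, we must show that $e^{s\mu_n}o_{u,x}(\mu_{n-1}-\mu_n)$ and $(ab/m)^s$ have the same mean.

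Since $\E[e^{t\mu_n}]=b^t\Gamma(x+u+t)/\Gamma(x+u)$, averaging the first variable over $\mu_n$ gives
\begin{align*}
\int\frac{\Gamma(t)\Gamma(s-t)\Gamma(\nu-t)}{\Gamma(s)\Gamma(\nu)}b^tm^{s-t}\dd t
&=\frac{m^s}{\Gamma(s)}\int_0^\infty q^{s-1}e^{-q}\Big(1+\frac{mq}b\Big)^{-\nu}dq\\
&=\frac{b^sm^{1-\nu}e^{b/m}}{\Gamma(s)}\int_0^m(m-p)^{s-1}p^{\nu-s-1}e^{-b/p}dp,
\end{align*}
where $q=b/p-b/m$. Integrating against $m^{\nu-1}e^{-m/a-b/m}dm$ yields $(ab)^s\int_0^\infty p^{\nu-s-1}e^{-p/a-b/p}dp$. This proves \eqref{eq:QQ}.

By \eqref{eq:baxter} and \eqref{eq:BF}, it follows that $\hat g(z)=B_u(z)R_z(x)$. The right boundary is treated by $\la\mapsto\la^*$. We conclude as in the proof of Theorem \ref{th:layers}.
\end{proof}

Let $F_n(x,y)$ be the analytic continuation of $J_n^s[R(x)R(y)]$ from $\Re x,\Re y>s/n$.

\begin{proposition}\label{prop:quadratic}
For $w\in\I\R\setminus\{0\}$,
\[F_n(w,-w)=F_n(1+w,1-w)+\Phi_\LG(w)\,J_{n-2}^s[1].\]
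\end{proposition}
\begin{proof}
For $\Re(x-z_j)>-1$, the poles of $R(x)$ are those of $\prod_j(x-z_j)^{-1}$. In an integral over $m$ variables, partial fractions and symmetry allow us to replace this product by $m(x-z_1)^{-1}\prod_{j>1}(z_1-z_j)^{-1}$. The new denominators are cancelled by zeros of $\Delta$, and we obtain a Cauchy integral in $z_1$. So when $x$ crosses the contour from right to left, the integral acquires $m$ times the term obtained by setting $z_1=x$ in $(x-z_1)$ times the integrand.

Move $x$ horizontally to $w$, and then $y$ horizontally to $-w$. Let $C(x)=\prod_j\Gamma(z_j+x)/\Gamma(z_j-x)$. The first step adds
\begin{equation}\label{eq:single}
\frac{G(x)\Gamma(y-x)}{\Gamma(2x)\Gamma(x+y)}J_{n-1}^{s-x}[C(x)R(y)].
\end{equation}
In the second step, the original integral produces \eqref{eq:single} with $x$ and $y$ exchanged, and \eqref{eq:single} produces
\begin{equation}\label{eq:double}
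\frac{G(x)G(y)}{\Gamma(2x)\Gamma(2y)}J_{n-2}^{s-x-y}[C(x)C(y)].
\end{equation}
No other pole is met, because $0<s/(n-1)<1$ and $\Im x\ne\Im y$.

At $(x,y)=(w,-w)$, both terms of type \eqref{eq:single} vanish because of the factor $1/\Gamma(x+y)$. Since $C(w)C(-w)=1$, the term \eqref{eq:double} equals $\Phi_\LG(w)J_{n-2}^s[1]$. Finally, $R(w)R(-w)=R(1+w)R(1-w)$ identically in $z$, so the remaining $n$-variable integral is $F_n(1+w,1-w)$.
\end{proof}

\subsection{The limit $n\to\infty$}
We now view the layers as a chain. Let $\mathbf P$ be the law of the walk $X=(X_0=0,\dots,X_N)$ whose steps are logarithms of $\IG(\alpha)$ variables. The discrete version of \eqref{eq:kab} is
\[S(X,Y)=\sum_{i=1}^Ne^{Y_i-X_{i-1}},\qquad k_{a,b}(X,Y)=S(X,Y)^{-a-b}e^{-b(X_N-Y_N)}.\]
Put $X^j_i=\la^i_j-\la^0_j$. Layers $j$ and $j+1$ interact through $\exp(-e^{-(\la^0_j-\la^0_{j+1})}S(X^j,X^{j+1}))$. Integrating out the differences $\la^0_j-\la^0_{j+1}$ gives, for a function $F$ of the $X^j$,
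\begin{equation}\label{eq:chain}
\cZ_n[F]=c_n\,\bE\Big[F\,e^{-sX^1_N}\prod_{j\text{ odd}}k_{u+s,v}(X^j,X^{j+1})\prod_{j\text{ even}}k_{s,0}(X^j,X^{j+1})\Big].
\end{equation}
Here $1\le j<n$, the $X^j$ are independent with law $\mathbf P$, and $c_n=\Gamma(\alpha)^{nN}\Gamma(u+v+s)^{n/2}\Gamma(s)^{n/2-1}$.

Inserting $e^{(s-t)D}$ replaces the last factor $\Gamma(u+v+s)k_{u+s,v}$ by $\Gamma(u+v+t)k_{u+t,v}$. Inserting $e^{(s-t')D'}$ replaces the first such factor, together with $e^{-sX^1_N}$, by $\Gamma(u+v+t')k_{u,v+t'}\,e^{-sX^2_N}$.

Keeping the first or the last term of $S$ gives
\begin{equation}\label{eq:kbounds}
k_{1,0}\le e^{-Y_1},\qquad k_{0,1}\le e^{-(X_N-X_{N-1})},\qquad k_{a,b}=k_{1,0}^ak_{0,1}^b .
\end{equation}
The two upper bounds are Gamma variables, so $k_{a,b}$ has all moments when $a,b\ge0$. Fix $0<\delta<\min(u,v,\alpha/4)$ such that $u+\delta$ and $v+\delta$ are not integers. Since $k_{0,1}/k_{1,0}=e^{Y_N-X_N}$, we also have $k_{a,b}\in L^4$ when one index is at least $-\delta$ and the other is at least $\delta$.

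The operator $T=k_{u+s,v}\,k_{s,0}$ on $L^2(\mathbf P)$ is thus Hilbert--Schmidt with a strictly positive kernel. By Jentzsch's theorem \cite[Section V.6]{Sch}, it has a simple eigenvalue $\theta>0$ that strictly dominates the rest of the spectrum, with positive right and left eigenfunctions $\varrho$ and $\varrho^*$. This has two consequences as $n\to\infty$. First, $\cZ_{n-2}[1]/\cZ_n[1]$ converges to some $\zeta>0$. Second, observables at the top and at the bottom of the chain decorrelate under $\cZ_n[\cdot]/\cZ_n[1]$, provided that integrating out the outer layers leaves functions in $L^2(\mathbf P)$.

In the limit, the top layer has density proportional to $\varrho(X)e^{-sX_N}$. The two bottom layers have density proportional to $\varrho^*(X)k_{u+s,v}(X,Y)$, and we denote the corresponding expectation by $\bE_*$. For large $\Re x$, define
\begin{equation}\label{eq:Q}
Q(x)=\int_{s/2+\I\R}\frac{\Gamma(t)\Gamma(s-t)\Gamma(u+v+t)}{\Gamma(s)\Gamma(u+v+s)}\,r_{u,x}(t)\,\bE_*\big[S^{s-t}\big]\dd t .
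\end{equation}
Move the contour to $\Re t=-u-\delta$. The residues at $t=0,-1,\dots$ are polynomials in $x$, so $Q$ extends analytically to $\Re x>-\delta$.

Let $M$ be the Markov operator that takes a row $h=(H(m+i,m))_{0\le i\le N}$ to the next one. For $\phi\ge0$ on $\R^{N+1}$ of degree $-s$, put $\mu(\phi)=\bE[\varrho(X)\phi(X)]$.

\begin{proposition}\label{prop:Q}
We have
\begin{equation}\label{eq:wronskian}
Q(w)Q(-w)=Q(1+w)Q(1-w)+\zeta\,\Phi_\LG(w),\qquad w\in\I\R,
\end{equation}
and
\begin{equation}\label{eq:eigen}
Q(\alpha)\,\mu(M\phi)=\mu(\phi).
\end{equation}
Consequently, $E_\LG(-s)=-\log Q(\alpha)$.
\end{proposition}
\begin{proof}
Let $m_n(t,t')=\cZ_n[e^{(s-t)D+(s-t')D'}]/\cZ_n[1]$. On the strips $-u-\delta\le\Re t\le s$ and $-v-\delta\le\Re t'\le s$, these functions are analytic and uniformly bounded. They converge to a product, whose first factor is $\frac{\Gamma(u+v+t)}{\Gamma(u+v+s)}\bE_*[S^{s-t}]$.

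Lemma \ref{lem:obs} expresses $F_n(x,y)/J_n^s[1]$ as a double integral of $m_n$. Move both contours to the left as above. By dominated convergence, $F_n(x,y)/J_n^s[1]\to Q(x)\tilde Q(y)$ for $\Re x,\Re y>-\delta$, where $\tilde Q$ is the analogue of $Q$ at the top of the chain. With one insertion omitted, the same argument shows that, for $\Re x>0$,
\begin{equation}\label{eq:Qlim}
Q(x)=\lim_{n\to\infty}\frac{J_n^s[R(x)]}{J_n^s[1]}=\tilde Q(x).
\end{equation}
Now \eqref{eq:wronskian} follows from Proposition \ref{prop:quadratic}.

For \eqref{eq:eigen}, we may assume that $\phi(h)e^{sh_N}$ is bounded. The same then holds for $M\phi$, because $Z(m+N+1,m+1)$ is at least $Z(m+N,m)$ times two weights. Let $O=e^{s(X_1^{n-1}+X_1^n)}$, so that $Oe^{s\la^0_n}=e^{s(\la^1_{n-1}+\la^1_n-\la^0_{n-1})}$.

Apply Lemma \ref{lem:moves}(i) at vertex $0$. This makes the first step vertical and turns $Oe^{s\la_n^0}$ into $e^{s\la_n^0}$. Then apply (ii) at vertices $1,\dots,N-1$, and (i) at vertex $N$. The path is horizontal again, and the top layer has been updated by one row of the polymer recursion. Therefore
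\[\cZ_n\big[e^{sX_N^1}(M\phi)(X^1)\,O\big]=\cZ_n\big[e^{sX_N^1}\phi(X^1)\big].\]
The first move alone, combined with Theorem \ref{th:layers} for $\tau=(-,+,\dots,+)$, gives $\Gamma(s)^2\cZ_n[O]=J_n^s[R(\alpha)]$. By \eqref{eq:kbounds}, the product of $O$ and the last two kernels in \eqref{eq:chain} is at most $k_{u,v}(X^{n-1},X^n)$, so decorrelation applies. Dividing by $\cZ_n[1]$ and using \eqref{eq:Qlim} proves \eqref{eq:eigen}.

Finally, take $\phi=e^{-sh_N}$. By Lemma \ref{lem:products}(ii), $M^m\phi(h)\asymp(\sum_{i\ge1}e^{h_i})^{-s}e^{mE_\LG(-s)}$. The first factor has finite positive $\mu$-integral. Iterating \eqref{eq:eigen} gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{th:LG}}
It remains to prove (i). We first settle uniqueness.
\begin{lemma}\label{lem:unique}
Let $u,v>0$, and let $\Phi$ be $\Phi_\LG$ or $\Phi_\KPZ$. For each $\sigma<0$, \eqref{eq:V} has at most one positive solution. For complex $\sigma$ near $0$, it has a unique solution with $|\zeta|$ and $\sup|V(w)|e^{|w|}$ small. This solution is analytic in $\sigma$, and it is positive when $\sigma<0$.
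\end{lemma}
\begin{proof}
A positive solution satisfies $|\sK V(w)|\le C\log(2+|w|)$, so it decays exponentially. If there are two, their difference $W=V_1-V_2$ has integral zero, and
\[\log(e^{V_1}-1)-\log(e^{V_2}-1)=\log(\zeta_1/\zeta_2)+\sK W.\]
Multiply by $W$ and integrate. The left side is positive unless $W=0$. The right side is at most $0$, because
\[\Re\psi(1+\I y)=\psi(1)+\int_0^\infty\frac{1-\cos ty}{e^t-1}dt\]
is a conditionally negative definite kernel. Hence $W=0$.

In the norm $\sup|V(w)|e^{|w|}$, the map $(\zeta,V)\mapsto\log(1+\zeta\Phi e^{\sK V})$ is analytic near $(0,0)$ and vanishes at $\zeta=0$. The implicit function theorem gives an analytic solution $V=\zeta\Phi+O(\zeta^2)$. Since $\int\Phi>0$, the relation between $\zeta$ and $\sigma$ can be inverted, and $\sigma<0$ corresponds to $\zeta>0$.
\end{proof}

\emph{Step 1: behaviour of $Q$ at infinity.} Let $\Re x\ge0$ with $|x|$ large, and let $t$ lie in a fixed vertical strip, away from the poles $x-u+\mathbb Z_{\ge0}$. Stirling's formula gives
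\begin{equation}\label{eq:rbound}
|r_{u,x}(t)|\le C|x|^{-2\Re t}(1+|t|)^Ce^{\pi|\Im t|}.
\end{equation}
The other factors in \eqref{eq:Q} are $O((1+|t|)^Ce^{-3\pi|\Im t|/2})$. Let $K\ge0$ be an integer, let $c\in[\frac14,\frac34]$, and write $(a)_k=\Gamma(a+k)/\Gamma(a)$. For $\Re x>u+s+K+1$, moving the contour to the right gives
\begin{equation}\label{eq:expansion}
Q(x)=\sum_{k=0}^K\frac{(-1)^k(s)_k(u+v+s)_k}{k!}\,r_{u,x}(s+k)\,\bE_*[S^{-k}]+\int_{s+K+c+\I\R}(\cdots)\dd t,
\end{equation}
with the integrand of \eqref{eq:Q}. By \eqref{eq:rbound}, the integral is $O(|x|^{-2(s+K+c)})$.

For smaller $\Re x\ge0$, choose $c$ so that the contour stays away from the poles $t=x-u+k$. A bounded number of these poles then contribute residues. They are exponentially small in $|x|$, by the same bounds. Taking $K=0$, we get
\begin{equation}\label{eq:Qinfty}
Q(x)=x^{-2s}\big(1+O(|x|^{-1/2})\big),\qquad\Re x\ge0 .
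\end{equation}
The operator $T$ is continuous in $s\in[0,\infty)$ for the Hilbert--Schmidt norm, and so $\varrho^*$ is continuous too. Hence \eqref{eq:Qinfty} is locally uniform in $s\ge0$, and $Q(x)$ is jointly continuous in $s\ge0$ and $x$. At $s=0$, the factor $1/\Gamma(s)$ in \eqref{eq:expansion} shows that $Q\equiv1$.

\emph{Step 2: $Q$ has no zero with $\Re x\ge0$.} The set of $s\ge0$ for which this holds contains $0$, and it is open by Step 1. Let $s>0$ be a limit point of this set. By Hurwitz's theorem, $Q$ has no zero with $\Re x>0$. As $Q$ is real on the real axis, \eqref{eq:wronskian} gives $|Q(w)|\ge|Q(1+w)|>0$ on $\I\R$. So the set is also closed, and it equals $[0,\infty)$.

\emph{Step 3: the functional equation.} Define $V(w)=\log\big(1+\zeta\Phi_\LG(w)/|Q(1+w)|^2\big)$. This function is even and nonnegative, and it decays exponentially. The function $\log Q(x)-\log Q(x+1)$ is analytic for $\Re x\ge0$ and vanishes at infinity. By \eqref{eq:wronskian}, its real part on $\I\R$ is $V/2$. The Schwarz formula therefore gives
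\[\log Q(x)-\log Q(x+1)=\int_{\I\R}\frac{V(w)}{x-w}\dd w,\qquad\Re x>0.\]
Summing over $x,x+1,\dots,x+K-1$, we obtain
\[\log Q(x)=\log Q(x+K)+\int_{\I\R}\big(\psi(x+K-w)-\psi(x-w)\big)V(w)\dd w.\]
Let $K\to\infty$ and use \eqref{eq:Qinfty}. The coefficient of $\log K$ must vanish, so
\[\int_{\I\R}V(w)\dd w=2s,\qquad\log Q(x)=-\int_{\I\R}\psi(x-w)V(w)\dd w .\]
In particular, $|Q(1+w)|^{-2}=e^{\sK V(w)}$. Thus $(\zeta,V)$ is a positive solution of \eqref{eq:V}, and Proposition \ref{prop:Q} gives \eqref{eq:ELG}.

By Lemmas \ref{lem:products}(iii) and \ref{lem:unique}, both sides of \eqref{eq:ELG} are analytic near $0$ when $V$ is the small solution. They agree for small $\sigma<0$, hence in a neighbourhood of $0$.\qed

\section{Application to the open KPZ equation}\label{sec:KPZ}

\subsection{High temperature limit}
Let $u,v\in\R$. We take $N$ even, $\eps=L/N$ and $\alpha=\frac12+\eps^{-1}$, as in \cite{BCY}, and let $N\to\infty$.

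\begin{proposition}\label{prop:limit}
For every $\sigma\in\R$, the limit $E_\KPZ(\sigma)$ exists, and
\[E_\KPZ(\sigma)=\lim_{\eps\to0}\frac{E_\LG(\sigma)-2\sigma\log\eps}{2\eps^2}.\]
The $k$-th cumulant of $h(t,0)$ is $tE_\KPZ^{(k)}(0)+O(1)$.
\end{proposition}
\begin{proof}
Give the vertex $(i,j)$ the time $i+j$ and the position $i-j$. Write $\eps^{-1}\omega=\bar\omega(1+\eta)$ with $\E\eta=0$. Then $\bar\omega=\frac12$ in the bulk. On the two boundaries, $\bar\omega$ equals $(1+\eps(u-\frac12))^{-1}$ and $(1+\eps(v-\frac12))^{-1}$. In the bulk, $\E\eta^2\sim\eps/2$. Everywhere, $\E\eta^4=O(\eps^2)$, and $\E(1+\eta)^m\le e^{C\eps m(m-1)}$ for bounded integers $m\ge0$.

Give each point of $2\eps\mathbb Z\cap[0,L]$ the mass $2\eps$. For even $k$, define a kernel on this set by
\[A^\eps_k(y,x)=\frac1{2\eps}\sum_\pi\prod_{p\in\pi}\eps^{-1}\omega_p .\]
The sum runs over $k$-step paths from position $x/\eps$ to position $y/\eps$, with the first vertex omitted. These kernels compose. Let $q_k$ be the sum over $k$-step paths of the weights $\bar\omega(\pi)=\prod_{p\in\pi}\bar\omega_p$.

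\emph{Step 1: the mean.} Up to a factor $2^{\pm1}$ at boundary endpoints, $q_k$ is the kernel of the reflected simple random walk, weighted by $1+O(\eps)$ at each visit to the boundary. For $k=O(\eps^{-2})$, the unweighted kernel is $O((k+1)^{-1/2})$. Expand the weight over sets of $j$ visits. The $j$-th term is at most $C^{j+1}(k+1)^{-1/2}/\Gamma(\frac{j+1}2)$. After division by $2\eps$, it converges by the local limit theorem to the $j$-th term of the Duhamel series for the Robin heat kernel with parameters $u-\frac12$ and $v-\frac12$.

Hence $q_k/2\eps$ converges to that kernel at interior points. The same expansion shows that $q_k\le C(k+1)^{-1/2}$ and that the row and column sums of $q_k$ are bounded. For $k\eps^2\in[\frac12,3]$, Jensen's inequality for the bridge gives $q_k\ge c\eps$.

\emph{Step 2: positive moments.} Let $k\eps^2\in[\frac12,3]$, fix the endpoints, and let $\beta\ge1$. Expanding over sets of $j$ common vertices of two paths gives
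\begin{equation}\label{eq:overlap}
\eps^{-2}\sum_{\pi,\pi'}\bar\omega(\pi)\bar\omega(\pi')(1+\beta\eps)^{|\pi\cap\pi'|}\le C\sum_{j\ge0}\frac{(j+1)^2(C\beta)^j}{\Gamma(1+j/2)}<\infty.
\end{equation}
Indeed, each term is a product of $j+1$ squared kernels. We bound the one with the longest time step by $C(j+1)/k$, and sum the others using $\sum q_l^2\le C(l+1)^{-1/2}$. By H\"older's inequality over pairs of paths, \eqref{eq:overlap} bounds every positive moment of $A=A^\eps_k(y,x)$, uniformly in $\eps$, $x$ and $y$.

\emph{Step 3: negative moments.} We use the concentration argument of \cite{CH}. The variables $\rho_p=\omega_p^{-1/2}$ have densities proportional to $\rho^{2a-1}e^{-\rho^2}$ with $a\ge\frac12$, which are uniformly log-concave. The function $\log A$ is convex in $\rho$, and
\[|\nabla\log A|^2=4\sum_p\omega_p\,P(p\in\pi)^2,\]
where $P$ is the polymer measure. Thus $\E[A^2|\nabla\log A|^2]$ is at most a constant times the left side of \eqref{eq:overlap} with $\eps|\pi\cap\pi'|$ inserted. It is therefore bounded.

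By the Paley--Zygmund and Markov inequalities, there are constants $c,C$ such that the event $\mathcal A=\{A\ge c,\ |\nabla\log A|\le C\}$ has probability at least $c$. Convexity gives $\log A\ge\log c-C\operatorname{dist}(\rho,\mathcal A)$. For uniformly log-concave product measures, this distance has a Gaussian tail that does not depend on the dimension \cite[Chapter 2]{Le}. So every negative moment of $A$ is uniformly bounded.

\emph{Step 4: convergence in law.} Let $\mathsf Z_t(y,x)$ be the propagator of the stochastic heat equation, and let $k\eps^2\to t$. We follow \cite{AKQ,Wu}. Both $\|A_k^\eps\|$ and $A^\eps_k(y,x)$, for interior points $x,y$, are multilinear polynomials in the independent variables $\eta_p/\sqrt{\E\eta_p^2}$. These variables have bounded fourth moments. For such polynomials, \cite[Theorem 2.3]{CSZ} gives convergence in law to the corresponding Wiener chaos series, provided that each rescaled coefficient kernel converges in $L^2$ and that the tails of the series are uniformly small in $L^2$.

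Here each vertex occupies a cell of area $2\eps^3$, and $(2\eps)^2\cdot\eps/2=2\eps^3$, so the limiting noise has unit strength. By Step 1, the coefficient kernels converge boundedly when all time steps are bounded below. The estimates behind \eqref{eq:overlap} show that short time steps and the tails of the series are uniformly negligible. The boundary vertices fill a vanishing area. Hence $\|A_k^\eps\|\Rightarrow\|\mathsf Z_t\|$ and $A_k^\eps(y,x)\Rightarrow\mathsf Z_t(y,x)$.

\emph{Step 5: the continuum kernel.} By Steps 2--4 and Fatou's lemma, $\mathsf Z_t(y,x)$ has bounded moments of all real orders, uniformly in $x,y$ and $t\in[1,2]$. It is H\"older continuous in $y$ in every $L^p$, uniformly in $x$ \cite[Theorem 2.1]{P}. The same holds with $x$ and $y$ exchanged, by time reversal. Kolmogorov's criterion, applied to $\mathsf Z_t$ and $1/\mathsf Z_t$, shows that every $\sigma$ is admissible for these kernels. Lemma \ref{lem:products}, applied to the unit-time propagators, gives the existence of $E_\KPZ$ and the statement on cumulants.

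\emph{Step 6: exchange of limits.} Let $k_0=2\lfloor\eps^{-2}/2\rfloor$. By Steps 2 and 3 and Jensen's inequality, $A_{k_0}^\eps$ satisfies the hypothesis of Lemma \ref{lem:products}(i), with $c$ independent of $\eps$. A row of the strip and a line of constant time are separated by finitely many weights. The exponent in that lemma is therefore $\gamma^\eps=\frac{k_0}2(E_\LG(\sigma)-2\sigma\log\eps)$, and
\[\big|\log\E\|A^\eps_{jk_0}\|^\sigma-(j+1)\gamma^\eps\big|\le C\qquad\text{for all }j\ge1.\]
For fixed $j$, the variables $\|A^\eps_{jk_0}\|^\sigma$ are uniformly integrable, by the moment bounds of order $2\sigma$. Their means thus converge to $\E\|\mathsf Z_j\|^\sigma$. Using Lemma \ref{lem:products}(i) for $\mathsf Z_1$ as well, we get $\limsup_\eps|\gamma^\eps-E_\KPZ(\sigma)|\le C'/j$. Since $j$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{th:KPZ}(i) and (iii)}
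We will use the expansion
\begin{equation}\label{eq:psi}
\psi(\alpha+w)+\psi(\alpha-w)=-2\log\eps+\eps^2\big(\tfrac1{12}-w^2\big)+O\big(\eps^4(1+|w|^4)\big),
\end{equation}
valid for bounded real $w$ and for all $w\in\I\R$.

Let $s=-\sigma$, and restrict $(s,u,v)$ to a cube $(-b,b)^3$. Put $\bar X_i=X_i-i\log\eps$. By Donsker's theorem, the rescaled walk $\bar X$ converges to a standard Brownian motion on $[0,L]$. By Doob's inequality, each exponential moment of $\max_i|\bar X_i|$ is bounded for small $\eps$. Moreover,
\[S(X,Y)=\eps\sum_{i=1}^Ne^{\bar Y_i-\bar X_{i-1}},\qquad X_N-Y_N=\bar X_N-\bar Y_N.\]
So all the kernels that we need are bounded by $C\exp(C\max|\bar X|+C\max|\bar Y|)$, with $C$ depending only on $b$ and $L$. This has two consequences.

First, for small $\eps$, $T$ is an analytic family of Hilbert--Schmidt operators on the cube, with strictly positive kernels. Thus $\varrho$ and $\varrho^*$ are real-analytic there. Define $Q(\alpha)$ on the cube by \eqref{eq:expansion}, with $c=\frac12$ and a fixed $K>3b+1$. This function is real-analytic too. For $\phi$ equal to $e^{-sh_N}$ times a fixed bounded function of the increments, both $\phi$ and $M\phi$ are analytic in $(s,u,v)$ with values in $L^2(\mathbf P)$. Hence \eqref{eq:eigen} extends from $s,u,v>0$ to the whole cube. As in Proposition \ref{prop:Q}, we deduce that $E_\LG(-s)=-\log Q(\alpha)$ on the cube.

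Second, realize the convergence of the walks almost surely on one probability space. The discrete kernels then converge to the kernels \eqref{eq:kab} in Hilbert--Schmidt norm. Since the top eigenvalue of the limit is simple and isolated, $\varrho^*$ converges in $L^2$. Therefore $\bE_*[S^{-p}]$ converges to its Brownian counterpart for every real $p$.

Now $r_{u,\alpha}(s+k)=\eps^{2s+2k}(1+O(\eps))$, so \eqref{eq:expansion} and \eqref{eq:rbound} give
\[Q(\alpha)=r_{u,\alpha}(s)\Big(1-\eps^2s(s+u+v)\bE_*[S^{-1}]+O(\eps^3)\Big).\]
Also, $\log r_{u,\alpha}(s)=-\int_u^{u+s}(\psi(\alpha+y)+\psi(\alpha-y))dy$. With \eqref{eq:psi}, this yields
\[E_\LG(-s)+2s\log\eps=\eps^2\Big(\frac s{12}-\frac{(u+s)^3-u^3}3+s(s+u+v)\bE_*[S^{-1}]\Big)+O(\eps^3).\]
Since $b$ is arbitrary, Proposition \ref{prop:limit} gives \eqref{eq:Brownian} for all parameters. The Brownian kernels are entire functions of $(\sigma,u,v)$ in Hilbert--Schmidt norm. Analytic perturbation of the simple top eigenvalue then shows that \eqref{eq:Brownian} is real-analytic. This proves (i).

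The statement on cumulants in (iii) is part of Proposition \ref{prop:limit}. Since $E_\KPZ$ is finite and differentiable on $\R$, the large deviation principle follows from the G\"artner--Ellis theorem.\qed

\subsection{Proof of Theorem \ref{th:KPZ}(ii)}
Let $u,v>0$ and $\sigma<0$. Let $(\zeta^\eps,V^\eps)$ be the positive solution of \eqref{eq:V} with the weight $\Phi^\eps=\Phi_\LG/\Gamma(\alpha)^{2N}$. It exists by Theorem \ref{th:LG}, since the constant factor only rescales $\zeta$. On $\I\R$,
\[\frac{\Gamma(\alpha\pm w)^N}{\Gamma(\alpha)^{2N}}=\prod_{k\ge0}\Big(1+\frac{|w|^2}{(\alpha+k)^2}\Big)^{-N}.\]
Hence $\Phi^\eps\to\Phi_\KPZ$ locally uniformly, and $\Phi^\eps(w)\le Ce^{-c|w|}$ uniformly in $\eps$.

We have $\Re\psi(1+\I y)=\log(1+|y|)+O(1)$, and $\int V^\eps$ is fixed. Therefore $|\sK V^\eps(w)-\sK V^\eps(0)|\le C\log(2+|w|)$. With $\tilde\zeta=\zeta^\eps e^{\sK V^\eps(0)}$, it follows that
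\[\log\big(1+\tilde\zeta\,\Phi^\eps(w)(2+|w|)^{-C}\big)\le V^\eps(w)\le\log\big(1+\tilde\zeta\,\Phi^\eps(w)(2+|w|)^{C}\big).\]
The constraint $\int V^\eps=-2\sigma$ forces $\tilde\zeta$ to stay in a compact subset of $(0,\infty)$. Thus $V^\eps(w)\le Ce^{-c|w|}$, and $\zeta^\eps$ also stays in a compact subset of $(0,\infty)$. The functions $\sK V^\eps$ are uniformly Lipschitz.

By the Arzel\`a--Ascoli theorem, a subsequence of $(\zeta^\eps,V^\eps)$ converges to a positive solution of \eqref{eq:V} with $\Phi=\Phi_\KPZ$. This solution is unique by Lemma \ref{lem:unique}. Inserting \eqref{eq:psi} in \eqref{eq:ELG} and using Proposition \ref{prop:limit} gives \eqref{eq:EKPZ}. The statement near $\sigma=0$ follows from (i) and Lemma \ref{lem:unique}, by analyticity.\qed

\end{document}
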